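# Sharp boundedness for Bagnera–De Franchis manifolds, hyperelliptic manifolds and crystallographic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a complete structure theorem for Bagnera–De Franchis manifolds, with an exact count of the gluing data, and deduce that in dimension $g$ they form $\exp\Theta(g^2)$ families. We prove the same order of growth for free quotients of complex tori by arbitrary finite groups. The main step is that there are at most $C^{n^2}$ crystallographic groups of dimension $n$. This replaces Buser's doubly exponential bound and is optimal up to the value of $C$.

## 1. Introduction

A *hyperelliptic manifold* is a quotient $T/G$ of a complex torus by a free action of a finite group $G\ne1$ containing no translations. It is a *Bagnera–De Franchis (BdF) manifold* if $G$ is cyclic. A *family* is an equivalence class under deformation through hyperelliptic manifolds. Let $\mathrm{Hyp}(g)$ and $\mathrm{BdF}(g)$ be the numbers of families in complex dimension $g$. Let $s(n)$ be the number of isomorphism classes of $n$-dimensional crystallographic groups.

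### Previous results

These numbers are finite by Bieberbach's theorems. Catanese [Ca, Theorem 5.1] gave an explicit boundedness theorem for BdF manifolds. He describes them by modules over cyclotomic rings, a finite gluing subgroup subject to constraints, a translation and a complex structure, and shows that there are finitely many gluing subgroups. Demleitner [D] classified split BdF varieties of dimension at most $4$. Catanese and Corvaja [CC] described the Teichmüller spaces for general $G$.

The best general quantitative result I know of is Buser's bound $s(n)\le\exp\exp(4n^2)$ [Bus], which gives a doubly exponential bound for $\mathrm{Hyp}(g)$. Schwarzenberger [Sc] showed that $s(n)$ grows at least like $2^{n^2}$ and conjectured that this is the true growth. Burde's survey [Bur, Remark 2.10] records Buser's bound as the best he found, and the conjecture as open.

### New results

**Theorem 1 (sharp boundedness).** *There is an absolute constant $C$ such that*
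$$2^{\frac{2}{85}g^2-O(g)}\le \mathrm{BdF}(g)\le 2^{g^2+o(g^2)},\qquad 2^{\frac95g^2-O(g\log g)}\le \mathrm{Hyp}(g)\le C^{g^2}.$$
*Thus both numbers are $\exp\Theta(g^2)$, and $\mathrm{BdF}(g)/\mathrm{Hyp}(g)\to0$.*

The cyclic case rests on the following structure theorem. Let $G=\langle x\rangle$ have order $N\ge2$. Put $R_d=\mathbb Z[x]/(\Phi_d)$ and $\nu_k=\sum_{j=0}^{k-1}x^{jN/k}$ for $k\mid N$. Consider these data.

1. For each $d\mid N$, a finitely generated torsion-free $R_d$-module $M_d$ of rank $m_d$, with $m_1,m_2$ even and $\operatorname{lcm}\{d:m_d>0\}=N$. Put $V_d=M_d\otimes\mathbb Q$, $V=\bigoplus V_d$ and $V_{<d}=\bigoplus_{e<d}V_e$.
2. For the divisors $d$ in increasing order, an **arbitrary** $G$-homomorphism $\theta_d:M_d\to V_{<d}/\Lambda_{<d}$. Here $\Lambda_{<d}$ is the lattice built at the preceding step (initially $0$), and the next lattice is
$$\Lambda_{\le d}=\{(u,w)\in V_{<d}\oplus M_d:\ u+\Lambda_{<d}=\theta_d(w)\}.$$
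Put $\Lambda=\Lambda_{\le N}$.
3. A class $v\in M_1/\nu_N\Lambda$ with $v\notin\nu_p\Lambda$ for every prime $p\mid N$.
4. A complex structure $J$ on $V_{\mathbb R}$ commuting with $x$.

**Theorem 2 (structure).**

*(a) The map $\gamma(z)=xz+v/N$ generates a free action of $G$ on $(V_{\mathbb R},J)/\Lambda$. The quotients are exactly the BdF manifolds with group $\mathbb Z/N$.*

*(b) For given modules $M_d$, the number of choices in 2 is exactly*
$$\prod_{p\text{ prime},\ k\ge1,\ dp^k\mid N}p^{\varphi(d)m_dm_{dp^k}}.$$
*If $\dim V=2g$, this is at most $2^{g^2}$, whatever $N$ is.*

*(c) Two sets of data give biholomorphic manifolds if and only if there are $a\in(\mathbb Z/N)^\times$ and a group isomorphism $f:\Lambda\to\Lambda'$ with*
$$fx=x^af,\qquad f(v)\equiv av'\pmod{\nu_N\Lambda'},\qquad fJf^{-1}=J'.$$
*They give the same family if and only if this holds with the last condition weakened as follows: $fJf^{-1}$ and $J'$ give $x$ the same complex eigenvalue multiplicities, and induce the same orientations on $V'_{1,\mathbb R}$ and $V'_{2,\mathbb R}$.*

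The criteria in (a) and (c) are concrete forms of the general theory in [Ch] and [CC]. Part (b) replaces the constrained gluing subgroups of [Ca] by free parameters and counts them.

Part (a) also corrects the arXiv version of [Ca, Theorem 5.1]. Condition (C) there says that $v$ has order $N$ in $M_1/\nu_N\Lambda$, and this is not necessary for freeness. Indeed, let $b$ be a point of order $4$ on an elliptic curve $E$, and let
$$\gamma(z_1,z_2,w)=(z_2+b,\ z_1+b,\ iw)\quad\text{on }E\times E\times\mathbb C/\mathbb Z[i].$$
Then $\gamma^2$ has no fixed point, so the quotient is a BdF threefold with $N=4$. But $M_1/\nu_4\Lambda\cong(\mathbb Z/2)^2$.

For arbitrary groups we prove the following.

**Theorem 3.** *There is an absolute constant $C$ such that, for all $n\ge 1$:*

*(a) for every finite group $G$ and every $n$-dimensional $\mathbb QG$-module $V$, the $G$-lattices in $V$ form at most $C^{n^2}$ isomorphism classes;*

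*(b) $GL_n(\mathbb Z)$ has at most $C^{n^2}$ conjugacy classes of finite subgroups;*

*(c) $s(n)\le C^{n^2}$.*

All three bounds are optimal up to the value of $C$ (see §8). In particular $\log s(n)=\Theta(n^2)$, the order of growth conjectured by Schwarzenberger. We do not determine the optimal constants, so the finer assertion $\log_2s(n)\sim n^2$ is not proved here.

## 2. Preliminaries

A $G$-lattice in $V$ is a full $G$-stable lattice, over $\mathbb Z$ or $\mathbb Z_p$ according to context. All implied constants are absolute. We use standard facts on group cohomology, on maximal orders [R] and on Bieberbach groups [Ch], together with the following results.

**(M)** (Minkowski; see [Se, Lecture I].) Put
$$M(n,p)=\sum_{k\ge0}\Big\lfloor \frac{n}{p^k(p-1)}\Big\rfloor\le \frac{np}{(p-1)^2}.$$
Every finite $p$-subgroup of $GL_n(\mathbb Q)$ is conjugate into one fixed group of order $p^{M(n,p)}$. In particular only primes $p\le n+1$ occur. Reduction modulo $3$ is injective on finite subgroups of $GL_n(\mathbb Z)$.

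**(PW)** (Pálfy [Pa], Wolf [W].) A solvable completely reducible subgroup of $GL_n(\mathbb F_q)$ has order at most $q^{9n/4}$.

**(P)** (Pyber [Py].) The number of groups of order $m=\prod p^{\mu_p}$ with prescribed isomorphism types of Sylow subgroups is at most $m^{O(\max\mu_p)}$. We need this only for solvable groups.

**(AG)** (Aschbacher–Guralnick [AG].) Every finite group is generated by two conjugate solvable subgroups, hence by a solvable subgroup and one further element.

The result (AG) depends on the classification of finite simple groups. Its use in enumeration follows [Py]. It is not needed for Theorem 2, Theorem 3(a), or the bounds on $\mathrm{BdF}(g)$.

We often use Chebyshev's estimate $\pi(n+1)\log(n+1)=O(n)$. Also, if an element of $GL_n(\mathbb Q)$ has prime power order $q$, then $\varphi(q)\le n$, so $q\le2n$.

### Counting extensions

For $G$-lattices, $\operatorname{Ext}^1_G(L',L)=H^1(G,\operatorname{Hom}(L',L))$ is finite. If $L$ is a lattice in $V$ and $V^G=0$, then $H^1(G,L)=(V/L)^G$. Hence, if $L$ and $L'$ have no common rational constituent,
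$$\operatorname{Ext}^1_G(L',L)=\operatorname{Hom}_G(L',V/L).\tag{1}$$

Let $V=W_1\oplus\dots\oplus W_k$ as a $G$-module. The *graded pieces* of a lattice $L\subset V$ are the projections $L_i$ of $L\cap(W_1\oplus\dots\oplus W_i)$ to $W_i$. Put $\varepsilon=\prod_{j<i}|\operatorname{Ext}^1_G(L_i,L_j)|$. Building $L$ one step at a time and using the exact sequence for Ext gives two counting rules.

**(E1)** Lattices with graded pieces of given isomorphism types form at most $\varepsilon$ isomorphism classes.

**(E2)** If no two $W_i$ have a common constituent, at most $\varepsilon$ lattices in $V$ have given graded pieces.

For (E2), note that the lattices in $W_1\oplus W_2$ with graded pieces $L_1,L_2$ correspond bijectively to $\operatorname{Hom}_G(L_2,W_1/L_1)$, by taking graphs. Now use (1) and induction.

### Complex structures

**Lemma 1** (compare [CC]). *Let $\Gamma$ be a torsion-free crystallographic group on $\mathbb R^{2g}$ with point group $G$. The space $\mathcal J$ of $G$-invariant complex structures has at most $2^g$ components. The manifolds $(\mathbb R^{2g},J)/\Gamma$ with $J$ in one component are deformation equivalent.*

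*Proof.* We solve $J^2=-1$ in $\operatorname{End}_G(\mathbb R^{2g})$, a product of matrix algebras.

- In $M_m(\mathbb R)$ solutions exist only for even $m$. They form two components, distinguished by orientation.
- In $M_m(\mathbb C)$ they form $m+1$ components, distinguished by the multiplicity of the eigenvalue $i$.
- In $M_m(\mathbb H)$ they form one connected conjugacy class.

So an isotypic summand of real dimension $2k$ contributes at most $2^k$ components. Finally, $\mathcal J$ is the $G$-fixed locus in the complex manifold of all complex structures. It is therefore a complex manifold, and the quotients form a holomorphic family over it. ∎

## 3. Proof of Theorem 2

**(a)** Let $X=T/G$ be a BdF manifold with lattice $\Lambda$. Decompose $V=\Lambda\otimes\mathbb Q$ into isotypic parts $V_d$, and let $M_d$ be the graded pieces of $\Lambda$. These satisfy the conditions in 1, because $x$ is complex linear of order $N$. Taking graphs, the lattices with these graded pieces correspond bijectively to the sequences $(\theta_d)$.

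After a change of origin, the generator acts by $\gamma(z)=xz+b$ with $b\in V_{1,\mathbb R}$. The relation $\gamma^N=1$ says that $v=Nb$ lies in $\Lambda\cap V_1=M_1$.

The action is free exactly when $\gamma^{N/p}$ has no fixed point for each prime $p\mid N$. With $y=x^{N/p}$ we have $\gamma^{N/p}(z)=yz+v/p$. A fixed point exists if and only if $v/p\in\Lambda+(1-y)V_{\mathbb R}$. The projector $\nu_p/p$ has kernel $(1-y)V_{\mathbb R}$ and fixes $v$, so this condition is equivalent to $v\in\nu_p\Lambda$.

Adding $\nu_N\lambda$ to $v$ changes $b$ by $\lambda$ modulo $(1-x)V_{\mathbb R}$, which amounts to a change of origin. This proves (a).

**(b)** The map $\theta_d$ takes values in the kernel $F$ of $\Phi_d(x)$ on $V_{<d}/\Lambda_{<d}$. We have
$$|F|=|\det(\Phi_d(x)\mid V_{<d})|=\prod_{e<d}|\operatorname{Res}(\Phi_e,\Phi_d)|^{m_e}.$$
Since $M_d$ is locally free of rank $m_d$ over $R_d$, there are $|F|^{m_d}$ choices for $\theta_d$. For $e<d$, the resultant has absolute value $p^{\varphi(e)}$ if $d/e$ is a power of a prime $p$, and $1$ otherwise (E. Lehmer; see [Ap]). This gives the formula.

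Put $n_d=\varphi(d)m_d$, so that $\sum n_d=2g$. Call $d<e$ adjacent if $e/d$ is a power of a prime $p$. The binary logarithm of the count is
$$Q=\sum_{d<e\text{ adjacent}}\frac{\log_2p}{\varphi(e)}\,n_dn_e.$$
We maximize $Q$ over real $n_d\ge0$ with sum $2g$, using the argument of Motzkin and Straus. If $d,e$ are not adjacent, $Q$ is affine under transfer of mass between them. So some maximum is supported on a pairwise adjacent set $d_0<\dots<d_k$.

All ratios in this set are powers of a single prime $p$. Hence $p^j\mid d_j$, and $\varphi(d_j)\ge(p-1)p^{j-1}\ge2^{j-1}\log_2p$ for $j\ge1$. Writing $y_j=n_{d_j}$, we get
$$Q\le y_0y_1+\tfrac12\sum_{j\ge2}y_j(y_0+\dots+y_{j-1})\le\tfrac14\Big(\sum y_j\Big)^2=g^2.$$

**(c)** The lattice $\Lambda$ is the unique maximal abelian normal subgroup of $\pi_1(X)$. So a biholomorphism lifts to an affine isomorphism $z\mapsto fz+c$ of the tori, conjugating $\gamma$ to some generator $\gamma'^a$. Conversely, any such holomorphic map descends. For given $f$, a suitable $c$ exists exactly when $fx=x^af$ and
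$$(fv-av')/N\in\Lambda'+(1-x^a)V'_{\mathbb R}.$$
Applying the projector $\nu_N/N$ turns this into the stated congruence. The map is holomorphic exactly when $fJf^{-1}=J'$.

Along a deformation, $\pi_1$ is locally constant and the complex structure of the covering torus varies continuously. The resulting isomorphism of fundamental groups is induced by a real affine map, by Bieberbach's theorem. This gives $f,a$ as above, with $fJf^{-1}$ and $J'$ in the same component of $\mathcal J$. The converse follows from Lemma 1. By the proof of that lemma, the components are distinguished by the stated multiplicities and orientations. ∎

## 4. A bound for first cohomology

The next lemma is closely related to the bound $2^n$ for the number of extremal points of a flat orbifold (see [L]). We give a direct proof.

**Lemma 2.** *If $G$ is finite and $L$ is a $\mathbb ZG$-lattice of rank $n$, then $|H^1(G,L)|\le2^n$.*

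*Proof.* By the long exact sequence we may assume that $V=L\otimes\mathbb Q$ is irreducible. If it is trivial, then $H^1=0$. Otherwise $H^1(G,L)=\tilde L/L$, where
$$\tilde L=\{u\in V:\sigma u-u\in L\text{ for all }\sigma\in G\}$$
is again a $G$-lattice.

Fix an invariant inner product. For a nonzero Euclidean lattice $A$, put $\rho(A)=\operatorname{covol}(A)^{1/\operatorname{rk}A}$, the covolume being taken in its span. By Stuhler and Grayson [Gr], among the nonzero sublattices of $A$ minimizing $\rho$ there is a unique largest one, and it is saturated. For a $G$-lattice $A$ in $V$ this sublattice is $G$-stable, so it equals $A$. Thus $\rho(A')\ge\rho(A)$ for all nonzero $A'\subset A$.

Choose $\sigma$ acting nontrivially, and let $K$ be the kernel of $\sigma-1:\tilde L\to L$. With the quotient metric,
$$\operatorname{covol}(\tilde L/K)=\operatorname{covol}(\tilde L)/\operatorname{covol}(K),$$
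so $\rho(\tilde L/K)\le\rho(\tilde L)$. Since $\sigma-1$ has operator norm at most $2$,
$$\rho(L)\le\rho((\sigma-1)\tilde L)\le2\rho(\tilde L/K)\le2\rho(\tilde L).$$
Therefore $[\tilde L:L]=(\rho(L)/\rho(\tilde L))^n\le2^n$. ∎

## 5. Counting $p$-adic lattices

In this section $P$ is a finite $p$-group, lattices are over $\mathbb Z_p$, and $\kappa=(p-1)^{-2}$. We need exponents of size $O(\kappa n^2)$, because the bounds will be multiplied over all primes.

Let $W$ be a nontrivial irreducible $\mathbb Q_pP$-module of dimension $m$. Choose $y\in P$ mapping to a central element of order $p$ in the image of $P$. Then $W^y=0$. So $y$ makes each $P$-lattice $L\subset W$ a free module over $\mathcal O=\mathbb Z_p[\zeta_p]$, and
$$\operatorname{rk}_{\mathcal O}L=\frac m{p-1},\qquad |(W/L)^y|=p^{m/(p-1)}.\tag{2}$$

**Lemma 3.** *Let $L,L'$ be $P$-lattices of ranks $m,m'$.*

*(i) $|H^1(P,L)|\le p^{m/(p-1)}$.*

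*(ii) If $L\otimes\mathbb Q_p$ and $L'\otimes\mathbb Q_p$ are irreducible and nontrivial, then $|\operatorname{Ext}^1_P(L',L)|\le p^{\kappa mm'}$.*

*(iii) $|H^2(P,L)|\le|P|^m$. If $L^P=0$, then $|H^2(P,L)|\le|P|^{m/(p-1)}$.*

*Proof.* Put $W=L\otimes\mathbb Q_p$ and $T=W/L$. In (i) and (iii) we may assume $W$ irreducible, by the long exact sequence. For trivial $W$ we have $H^1=0$ and $|H^2|=|P^{\rm ab}|$. So assume $W$ nontrivial, and choose $y$ as above.

(i) We have $H^1(P,L)=T^P\subset T^y$. Apply (2).

(ii) The group $H^1$ of a lattice depends only on the image of the acting group. So we may assume that $P$ is faithful on $L\oplus L'$. Let $z\in P$ be central of order $p$. On each of $L,L'$ it acts trivially or without nonzero fixed vectors.

Suppose $z$ is nontrivial on both. Any $\langle z\rangle$-extension of $L'$ by $L$ is killed by $\Phi_p(z)$, since it splits rationally. It is thus an extension of free $\mathcal O$-modules, and it splits. Inflation–restriction gives
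$$\operatorname{Ext}^1_P(L',L)=H^1(P/\langle z\rangle,\operatorname{Hom}_{\mathcal O}(L',L)).$$
The coefficient lattice has rank $mm'/(p-1)$, so (i) applies.

Otherwise, using $\operatorname{Hom}(L',L)\cong\operatorname{Hom}(L^*,L'^*)$, we may assume that $z$ is trivial on $L'$ and nontrivial on $L$. By (1), the Ext group is $\operatorname{Hom}_P(L',T^z)$. By (2), $|T^z|=p^{m/(p-1)}$, and the $P$-module $L'$ has $m'/(p-1)$ generators. The bound follows.

(iii) For every $H\le P$ we have $H^2(H,L)=H^1(H,T)$. Choose a chain $\langle y\rangle=H_0\lhd\dots\lhd H_k=P$ with all indices $p$. The group $H^2(H_0,L)$ is a quotient of $L^y=0$. By inflation–restriction, each step of the chain multiplies $|H^1(H_i,T)|$ by at most
$$|H^1(H_{i+1}/H_i,T^{H_i})|\le|T^{H_i}|\le|T^y|=p^{m/(p-1)}.$$
Since $p^k\le|P|$, we are done. ∎

For an irreducible $\mathbb Q_pP$-module $V$, let $\mu(P,V)$ be the number of $P$-lattices in $V$ up to multiplication by powers of $p$.

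**Lemma 4.** *There is an absolute constant $c$ such that $2\mu(P,V)\le c^np^{\kappa n^2/2}$, where $n=\dim V$.*

*Proof.* We may assume that $P$ is faithful and nontrivial. We use induction on $n$, following Roquette's reduction for representations of $p$-groups.

*Case 1: every abelian normal subgroup of $P$ is cyclic.* Then $P$ is cyclic, or $p=2$ and $P$ is dihedral, semidihedral or generalized quaternion [Go, Theorem 5.4.10]. Let $A$ be $P$ in the cyclic case, and a cyclic subgroup of index $2$ otherwise. The subgroup of order $p$ of $A$ is central in $P$ and has no fixed vectors. So $V$ is a vector space over $K=\mathbb Q_p(\zeta)$, where $\zeta$ has order $|A|$, and $P$-lattices are modules over the valuation ring $\mathbb Z_p[\zeta]$.

We claim that $\dim_KV=1$ unless $P=Q_8$. This is clear for cyclic $P$. Otherwise $V$ is a simple module over the quaternion algebra $K\oplus Kt$, where $t\in P\setminus A$. For dihedral and semidihedral $P$ we can take $t^2=1$, so the algebra splits. For quaternion $P$ the algebra is $(-1,-1)_F$ with $F=\mathbb Q_2(\zeta+\zeta^{-1})$. It splits when $|P|\ge16$, since $[F:\mathbb Q_2]$ is then even. This proves the claim.

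When $\dim_KV=1$, the lattices are fractional ideals and $\mu\le n$. For $Q_8$, the module $V$ is the quaternion division algebra over $\mathbb Q_2$, with maximal order $\mathcal M$ satisfying $2\mathcal M\subset\mathbb Z_2[i,j]$. Each lattice lies between $2\mathcal Mu$ and $\mathcal Mu$, where $u$ is one of its elements of least valuation. So $\mu$ is finite in this single case. Choose $c\ge2$ large enough to cover it.

*Case 2: $P$ has a normal subgroup $E\cong(\mathbb Z/p)^2$.* The centre of $P$ is cyclic, since $V$ is faithful and irreducible. Hence $E\cap Z(P)=\langle z\rangle$ has order $p$, and $H=C_P(E)$ has index $p$. The other subgroups $E_1,\dots,E_p$ of order $p$ in $E$ are permuted transitively by $P$.

As $V^z=0$, we have $V=\bigoplus W_i$ with $W_i=V^{E_i}$. The $W_i$ are nontrivial, pairwise nonisomorphic $H$-modules of dimension $m=n/p$. They are irreducible because $V$ is induced from each of them.

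Let $L$ be a $P$-lattice, with graded pieces $L_i$ as an $H$-lattice. Fix $\sigma_i\in P$ with $\sigma_iW_1=W_i$. The projector onto $W_i$ is $e_i=p^{-1}\sum_{\tau\in E_i}\tau$. Therefore
$$\sigma_iL_1=L\cap W_i\subset L_i\subset e_iL\subset p^{-1}\sigma_iL_1 .$$
After scaling $L$, there are at most $\mu(H,W_1)$ choices for $L_1$. The inclusions then leave at most $2\mu(H,W_i)$ choices for each other $L_i$. By (E2), Lemma 3(ii) and induction,
$$2\mu(P,V)\le p^{\kappa m^2p(p-1)/2}\prod_{i=1}^p2\mu(H,W_i)\le c^np^{\kappa n^2/2}.\qquad∎$$

**Proposition 5.** *Let $G$ be any finite group and $V$ a $\mathbb Q_pG$-module of dimension $n$. The $G$-lattices in $V$ form at most $\big(c(n^2+1)\big)^np^{3\kappa n^2/2}$ isomorphism classes.*

*Proof.* Let $P$ be a Sylow $p$-subgroup. We first count $P$-lattices $L$. Write $V=V'\oplus V^P$ and $L'=L\cap V'$. Decompose $V'$ into irreducibles. By (E1) and Lemmas 3(ii) and 4, there are at most $c^np^{\kappa n^2/2}$ isomorphism types for $L'$.

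The quotient $L/L'$ is a trivial lattice $\mathbb Z_p^a$, so the extension class is a homomorphism $\mathbb Z_p^a\to H^1(P,L')$. Two homomorphisms with the same image differ by an element of $GL_a(\mathbb Z_p)$, by uniqueness of projective covers. They therefore give isomorphic lattices. A group of order $p^h$ has at most $p^{h^2}$ subgroups, so Lemma 3(i) leaves at most $p^{\kappa n^2}$ possible images. Thus there are at most $c^np^{3\kappa n^2/2}$ classes of $P$-lattices.

Now fix such a class $U$, and decompose $\operatorname{Ind}_P^GU=\bigoplus X_j$ into indecomposable lattices. We have
$$\dim\operatorname{Hom}_G(\operatorname{Ind}_P^GU,V)=\dim\operatorname{Hom}_P(U,V)\le n^2.$$
So at most $n^2$ of the $X_j$ admit a nonzero map to $V$.

Since $[G:P]$ is a unit in $\mathbb Z_p$, any $G$-lattice $L\subset V$ restricting to $U$ is a direct summand of $\operatorname{Ind}_P^GU$. By Krull–Schmidt, $L$ is isomorphic to a sum of at most $n$ of those $X_j$. This leaves at most $(n^2+1)^n$ possibilities. ∎

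## 6. The size of a genus

Two $\mathbb ZG$-lattices are in the same *genus* if they are isomorphic over every $\mathbb Z_p$. In this section $G\subset GL(V)$ is finite and $V$ is irreducible over $\mathbb Q$, of dimension $n$. Let $D=\operatorname{End}_G(V)$, a division algebra. Put $\delta=\dim_{\mathbb Q}D$ and $r=\dim_DV$, so that $n=r\delta$.

**Lemma 6.** *Each genus of lattices in $V$ contains at most $(2|G|)^{3\delta}$ isomorphism classes.*

*Proof.* Let $L\subset V$ be a lattice, let $\mathcal E=\operatorname{End}_G(L)$, and let $\mathcal M\supset\mathcal E$ be a maximal order of $D$. With hats denoting tensor product with $\hat{\mathbb Z}$, the classes in the genus of $L$ correspond to $D^\times\backslash\hat D^\times/\hat{\mathcal E}^\times$. Their number is at most $h\,[\hat{\mathcal M}^\times:\hat{\mathcal E}^\times]$, where $h$ is the number of right ideal classes of $\mathcal M$.

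*The index.* Let $\mathcal E^\#\subset D$ be the dual of $\mathcal E$ for the form $\operatorname{tr}_V(ab)$. This form is unimodular on $\operatorname{End}_{\mathbb Z}(L)$, in which $\mathcal E$ is saturated. So for $a\in\mathcal E^\#$ there is $u\in\operatorname{End}_{\mathbb Z}(L)$ with $\operatorname{tr}_V(ub)=\operatorname{tr}_V(ab)$ for all $b\in D$. Nondegeneracy on $D$ gives $a=|G|^{-1}\sum_\sigma\sigma u\sigma^{-1}$. Hence
$$\mathcal M\subset\mathcal E^\#\subset|G|^{-1}\mathcal E.\tag{3}$$
Thus $\hat{\mathcal E}^\times$ contains all units of $\hat{\mathcal M}$ congruent to $1$ modulo $|G|$. The index is therefore at most $|G|^\delta$.

*Small representatives.* The algebra $D_{\mathbb R}$ is closed under the adjoint $*$ of an invariant inner product on $V_{\mathbb R}$. Give it the norm $\|a\|^2=\operatorname{tr}_V(aa^*)/r$. The involution $*$ has determinant $\pm1$, so (3) gives
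$$\operatorname{covol}(\mathcal M)^2\le\operatorname{covol}(\mathcal E)^2=r^{-\delta}[\mathcal E^\#:\mathcal E]\le|G|^\delta .$$
Let $\operatorname{Nm}(a)$ be the determinant of left multiplication by $a$ on $D$. Then $\det_Va=\operatorname{Nm}(a)^r$, and the AM–GM inequality gives $|\operatorname{Nm}a|^{2/\delta}\le\|a\|^2/\delta$.

By Minkowski's theorem, a fractional right ideal $I$ contains $a\ne0$ with $\|a\|^2\le\delta\operatorname{covol}(I)^{2/\delta}$. Then $|\operatorname{Nm}a|\le\operatorname{covol}(I)$. So the equivalent ideal $a^{-1}I$ contains $\mathcal M$ with index at most $\operatorname{covol}(\mathcal M)\le|G|^{\delta/2}$.

*Counting them.* Let $\mathfrak p$ be a prime of the centre $F$ of $D$, and let $\mathfrak P$ be the prime ideal of $\mathcal M$ above it. The ring $\mathcal M/\mathfrak P$ is a matrix algebra over a finite field. Let $q_{\mathfrak p}\ge\operatorname{N}\mathfrak p$ be the cardinality of its simple module.

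Every fractional right ideal $I$ is locally principal, so $I\mathfrak P^{-1}/I\cong\mathcal M/\mathfrak P$. This module has fewer than $q_{\mathfrak p}$ simple submodules. Hence there are at most $q_{\mathfrak p}^\ell$ ideals $I\supset\mathcal M$ with $I/\mathcal M$ $\mathfrak p$-primary of length $\ell$. Primary decomposition gives
$$\sum_{I\supset\mathcal M}[I:\mathcal M]^{-3}\le\prod_{\mathfrak p}(1-q_{\mathfrak p}^{-2})^{-1}\le\zeta_F(2)\le2^\delta.$$
Thus $h\le2^\delta|G|^{3\delta/2}$, and the lemma follows. ∎

The order of $G$ can be as large as $2^nn!$, but it is smaller when $\delta$ is large.

**Lemma 7.** $\delta\log|G|=O(n^2)$.

*Proof.* Let $P$ be a Sylow subgroup of $G$ and $A$ a maximal abelian normal subgroup of $P$, so that $C_P(A)=A$. The $\mathbb Q$-algebra $B\subset\operatorname{End}(V)$ generated by $A$ is a product of $t$ fields, and $\dim B\le n$. Its idempotents split $V$ into $t$ nonzero $D$-subspaces, so $t\le r$.

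The image of $A$ in each field is cyclic of order at most $2n$. Hence $|A|\le(2n)^r$. The group $P/A$ embeds in $\operatorname{Aut}(B)$. An automorphism of $B$ is determined by $t$ homomorphisms $B\to\mathbb C$, so $|P/A|\le n^r$.

Consequently $|G|\le(2n^2)^{r\pi(n+1)}=\exp O(rn)$. Since $r\delta=n$, the lemma follows. ∎

## 7. Proof of Theorem 3

### Part (a)

Suppose first that $V$ is irreducible, and replace $G$ by its image. For $p\nmid|G|$ there is a single local isomorphism class. By Proposition 5, the number of genera is at most
$$\prod_{p\le n+1}\big(c(n^2+1)\big)^n\,p^{3n^2/(2(p-1)^2)}=\exp O(n^2).$$
Here we used Chebyshev's estimate and the convergence of $\sum_p(p-1)^{-2}\log p$. By Lemmas 6 and 7, each genus has $\exp O(n^2)$ classes. So there are at most $C_1^{n^2}$ classes, for an absolute constant $C_1\ge2$.

In general, let the irreducible summands of $V$ have dimensions $n_i$. By (E1) and Lemma 2, the number of classes is at most
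$$\prod_iC_1^{n_i^2}\prod_{j<i}2^{n_in_j}\le C_1^{n^2}.$$

### Part (b)

Let $\mathcal G_n$ be the set of isomorphism types of finite subgroups of $GL_n(\mathbb Z)$.

*Step 1: each $G\in\mathcal G_n$ has $\exp O(n^2)$ classes of lattices of rank $n$.* Let $K_m$ be the intersection of the kernels of the irreducible rational representations of $G$ of dimension $m$. There are at most $|G/K_m|$ such representations. By (M), only primes $p\le m+1$ divide $|G/K_m|$, and every Sylow subgroup of $G$ has order at most $4^n$. Thus $|G/K_m|\le4^{nm}$.

Summing over the compositions of $n$, we find at most $2^n4^{n^2}$ rational representations of dimension $n$. Now apply (a).

*Step 2: $\mathcal G_n$ contains $\exp O(n^2)$ solvable groups.* Let $S\subset GL_n(\mathbb Z)$ be finite and solvable. The kernel of its action on the semisimplification of $\mathbb F_3^n$ is a $3$-group. So (M) and (PW) give $|S|\le3^{3n/4}3^{9n/4}=27^n$.

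By (M), the number of possible lists of Sylow subgroups of $S$ is at most $\prod_pp^{M(n,p)^2}=\exp O(n^2)$. Each prime has exponent at most $2n$ in $|S|$. By (P), each list therefore belongs to $\exp O(n^2)$ groups.

*Step 3.* By Steps 1 and 2, $GL_n(\mathbb Z)$ has $\exp O(n^2)$ conjugacy classes of finite solvable subgroups. Fix representatives. By (AG), any finite subgroup is conjugate to some $\langle S,\sigma\rangle$ with $S$ a representative. This group is isomorphic to its reduction modulo $3$, which is determined by $S$ and $\sigma\bmod3$. There are fewer than $3^{n^2}$ choices for $\sigma\bmod 3$. Hence $|\mathcal G_n|=\exp O(n^2)$, and a second application of Step 1 proves (b).

### Part (c)

A crystallographic group is an extension of a finite group $G\subset GL_n(\mathbb Z)$ by $L=\mathbb Z^n$. By (b), it suffices to show that $\mathcal H=H^2(G,L)$ has order $\exp O(n^2)$.

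Let $e$ be the exponent of $G$. Then $e\le(2n)^{\pi(n+1)}=\exp O(n)$. Let $P$ be a Sylow $p$-subgroup and $L_p=L\otimes\mathbb Z_p$. The $p$-part of $\mathcal H$ embeds in the middle term of the exact sequence
$$H^2(P,L_p^P)\to H^2(P,L_p)\to H^2(P,L_p/L_p^P).$$
The first term is a sum of copies of $\operatorname{Hom}(P,\mathbb Q_p/\mathbb Z_p)$, so it is killed by $e$. The last has order at most $|P|^{n/(p-1)}$ by Lemma 3(iii). Therefore
$$|e\mathcal H|\le\prod_pp^{n^2p/(p-1)^3}=\exp O(n^2).$$

Write $G=\langle S,\sigma\rangle$ with $S$ solvable. Lemma 3(iii), applied to the Sylow subgroups of $S$, gives $|H^2(S,L)|\le|S|^n\le27^{n^2}$.

Let $\mathcal K$ be the kernel of restriction from $\mathcal H$ to $H^2(S,L)$, and identify $\mathcal H$ with $H^1(G,\mathbb Q^n/L)$. Each class in $\mathcal K$ is represented by a cocycle vanishing on $S$. Such a cocycle is determined by its value at $\sigma$. So $\mathcal K$ is a finite subquotient of $(\mathbb Q/\mathbb Z)^n$, and is generated by $n$ elements. Thus $|\mathcal K|\le e^n|e\mathcal K|$, and
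$$|\mathcal H|\le27^{n^2}e^n|e\mathcal H|=\exp O(n^2).\qquad∎$$

## 8. Proof of Theorem 1

### Upper bounds

By Bieberbach's theorem, the fundamental group determines its affine action. Lemma 1 and Theorem 3(c) give $\mathrm{Hyp}(g)\le2^gs(2g)=\exp O(g^2)$.

For $\mathrm{BdF}(g)$ we count the data of Theorem 2. We have $\varphi(d)\ge\sqrt{d/2}$ and $\sum\varphi(d)m_d=2g$. So every $d$ with $m_d>0$ is at most $8g^2$, and there are $O(g^{2/3})$ such $d$. Hence there are $\exp O(g\log g)$ rank vectors $(m_d)$, and each determines $N=\exp o(g)$.

The module $M_d$ is determined by $m_d$ and its Steinitz class. By Lemma 6, the class number of $R_d$ is at most $(2d)^{3\varphi(d)}$. So the modules contribute a factor $\exp O(g\log g)$. There are at most $2^{g^2}$ gluings, at most $N^{2g}=\exp o(g^2)$ classes $v$, and at most $2^g$ components for $J$. The product is $2^{g^2+o(g^2)}$.

### Lower bound for BdF manifolds

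Take $N=16$, an even integer $t>0$, and
$$(m_1,m_2,m_4,m_8,m_{16})=t\,(15,15,14,12,8).$$
Then $M=\bigoplus R_d^{m_d}$ has $\mathbb Z$-rank $170t$. The group $G$ acts trivially on
$$\bar M=M/(2,x-1)M=\bigoplus\mathbb F_2^{m_d},$$
which has dimension $64t$.

There are at least $2^{1024t^2}$ subspaces $U\subset\bar M$ of dimension $32t$. A given nonzero functional vanishes on a proportion at most $2^{-32t}$ of them. So all but a proportion $5\cdot2^{-17t}<\frac12$ surject onto each of the five summands. For such $U$, the preimage $L_U\subset M$ is a $G$-lattice projecting onto each $R_d^{m_d}$.

An isomorphism $L_U\otimes\mathbb Z_2\cong L_{U'}\otimes\mathbb Z_2$ therefore extends to an automorphism of $M\otimes\mathbb Z_2$. This forces $U$ and $U'$ into one orbit of $\prod GL_{m_d}(\mathbb F_2)$, a group of order at most $2^{854t^2}$. We obtain at least $2^{170t^2-1}$ lattices that are pairwise nonisomorphic over $\mathbb Z_2$.

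For large $g$, take $t$ to be the largest even integer with $85t<g$. Put $\Lambda=L_U\oplus\mathbb Z^{2g-170t}$, with trivial action on the second summand, and let $v$ be a basis vector of that summand. Then $v\notin\nu_2\Lambda$, so Theorem 2 gives a BdF manifold.

Its fundamental group determines $\Lambda$ up to the eight automorphisms of $G$. By Krull–Schmidt, $\Lambda$ determines $L_U\otimes\mathbb Z_2$. So we obtain at least
$$2^{170t^2-4}=2^{2g^2/85-O(g)}$$
different fundamental groups.

Allowing a trivial summand of any positive rank gives $2^{n^2/170-O(n)}$ flat manifolds of real dimension $n$ with pairwise nonconjugate point groups. This shows that each bound in Theorem 3 is optimal up to the value of $C$.

### Lower bound for hyperelliptic manifolds

We use a triangular construction in the style of Bott towers. Let $g$ be large, $E=\mathbb C/\mathbb Z[i]$, $a=\lfloor3g/5\rfloor$ and $K=E[2]^a$. Let $u=(u_1,\dots,u_a)\in K$ act on $E^g$ by
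$$z_j\mapsto\chi_j(u)z_j+\tau_j(u),$$
where the $\chi_j:K\to\{\pm1\}$ are pairwise distinct characters, and:

- for $j\le a$, the character $\chi_j$ depends only on $u_1,\dots,u_{j-1}$, and $\tau_j(u)=u_j$;
- for $j>a$, both $\chi_j$ and $\tau_j\in\operatorname{Hom}(K,E[2])$ are otherwise arbitrary.

The action is free: if $j$ is the first index with $u_j\neq0$, then $u$ translates $z_j$ by $u_j$. After factoring out the translations in $K$, we see that $E^g/K$ is hyperelliptic. The number of choices is at least
$$2^{a^2+6a(g-a)-O(g)}=2^{9g^2/5-O(g)}.$$
Different choices give different groups of deck transformations $\Gamma$, with $\mathbb Z[i]^g\subset\Gamma\subset\Delta^g$, where
$$\Delta=\{z\mapsto\pm z+b:\ b\in\tfrac12\mathbb Z[i]\}.$$

It remains to bound how many of these groups are isomorphic to a given $\Gamma$. Let $\Gamma_j\subset\Delta$ be its $j$-th projection, and let $A_j$ be twice the translation lattice of $\Gamma_j$. There are $O(1)$ possibilities for $\Gamma_j$. Also $|\Gamma_j/A_j|\le8$ and $\prod A_j\subset\Gamma$.

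An isomorphism $\Gamma\to\Gamma'$ is an affine conjugation. It permutes the coordinate planes, since these are the isotypic components of the point groups. So $\Gamma'$ is determined by $\Gamma$, a permutation $\omega$, the groups $\Gamma'_j$, and the induced isomorphisms $\Gamma_j/A_j\to\Gamma'_{\omega(j)}/A'_{\omega(j)}$. This gives at most $g!\exp O(g)$ possibilities.

Hence there are at least $2^{9g^2/5-O(g\log g)}$ different fundamental groups, and at least that many families. ∎
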